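# Sets of positive density contain all large dilates of every spherical configuration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a set of $n$ points on a sphere, and let $d\ge n$. We prove that every measurable subset of $\mathbb R^d$ of positive upper Banach density contains a congruent copy of $rP$ for all sufficiently large $r$. This proves a conjecture stated by Lyall and Magyar. Together with Graham's counterexamples, it characterizes the configurations for which Bourgain's simplex theorem holds in some dimension.

## 1. Introduction

The upper Banach density of a measurable set $A\subset\mathbb R^d$ is
$$\limsup_{L\to\infty}\ \sup_x\ L^{-d}\,|A\cap(x+[0,L]^d)|.$$
Call a finite set $P$ **$d$-unavoidable** if every $A\subset\mathbb R^d$ of positive upper Banach density contains a congruent copy of $rP$ for all $r\ge r_0(A,P)$. Call $P$ **spherical** if it lies on a sphere.

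### Previous results

- Two-point sets are $2$-unavoidable (Furstenberg–Katznelson–Weiss [FKW], Falconer–Marstrand [FM]).
- Any $n$ affinely independent points form an $n$-unavoidable set (Bourgain [B]).
- A non-spherical set is not $d$-unavoidable for any $d$ (Graham [G]).
- All large dilates of every configuration occur in arbitrarily small neighbourhoods of $A$, when $d\ge2$ (Ziegler [Z]).
- A product of simplices of dimensions $m_j$ is $d$-unavoidable for $d\ge\sum(m_j+1)$ (Lyall–Magyar [LM]).

In the introduction of [LM], Lyall and Magyar state the conjecture that every spherical set is $d$-unavoidable for large $d$. To my knowledge, subsets of products of simplices were the only known cases. These include no cyclic quadrilateral other than a rectangle.

Finite field analogues were proved by Lyall, Magyar and Parshall [LMP] for $k+2$ points spanning $k$ dimensions, and by Sun [S] for configurations whose affine relations have bounded integer coefficients. The related conjecture that every spherical set is Ramsey for arbitrary colourings was recently disproved by Pálvölgyi [P].

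### New results

**Theorem 1.** *Every spherical set of $n$ points is $d$-unavoidable for all $d\ge n$. Hence a finite set is $d$-unavoidable for some $d$ if and only if it is spherical.*

For simplices this is Bourgain's theorem, with the same dimension. It also applies, in $\mathbb R^7$, to Pálvölgyi's non-Ramsey heptagon. For products the dimension can be lowered.

**Theorem 2.** *Let $P_1,\dots,P_l$ be spherical sets, where $P_j$ has $n_j\ge2$ points and affine dimension $m_j$. Then $P_1\times\dots\times P_l$ is $d$-unavoidable whenever*
$$d\ge m_1+\dots+m_l+\max_j(n_j-m_j).$$

Thus a product of $l$ simplices needs one extra dimension instead of $l$. In particular, $m$-dimensional boxes are $(m+1)$-unavoidable. Kovač [K] noted that this problem was open in all dimensions below $2m$.

Both theorems follow from a stability property of the counting form. Let $\mathcal B(d,K)$ be the set of Borel functions $\mathbb R^d\to[-1,1]$ that vanish outside the ball of radius $K$ about $0$. For $P=\{a_1,\dots,a_n\}\subset\mathbb R^d$ put
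$$\Lambda_P(f_1,\dots,f_n)=\int_{SO(d)}\int_{\mathbb R^d}\prod_{i=1}^n f_i(x+Ra_i)\,dx\,dR,$$
where $dR$ is Haar probability measure. Translating or rotating $P$ does not change $\Lambda_P$.

**Theorem 3.** *If $P$ is spherical and $d\ge n\ge2$, then for every $K$,*
$$\lim_{r\to1}\ \sup_{f_i\in\mathcal B(d,K)}|\Lambda_{rP}(f_1,\dots,f_n)-\Lambda_P(f_1,\dots,f_n)|=0.$$

### Method

We start from the counting argument of Hart, Iosevich, Koh, Senger and Uriarte-Tuero [HIKSU], which has its roots in [B]. They remove one vertex at a time and use Cauchy–Schwarz and the pseudo-randomness of spheres to discard the oscillating part of the count.

If $P$ is affinely dependent, the sphere on which a vertex moves can shrink to a point, and Fourier decay is lost. We still remove one vertex at a time, but we rotate the whole remaining configuration about it. This shows that Gowers-uniform functions do not contribute (§3). Theorem 3 then reduces to nilsequences (§§4–7). Sphericity is used only in Lemma 11.

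### Quoted results

**(E)** Let $T_1,\dots,T_n$ be commuting measure-preserving transformations of a probability space, and let $\mu(E)>0$. Then $\frac1J\sum_{j\le J}\mu(\bigcap_iT_i^{-j}E)$ converges (Tao [T]) to a positive limit (Furstenberg–Katznelson [FK]).

A *nilmanifold* is a quotient $G/\Gamma$, where $G$ is a connected, simply connected nilpotent Lie group and $\Gamma$ is a lattice.

**(I)** (Green–Tao–Ziegler [GTZ].) For $s\ge1$ and $\delta>0$ there are $c,C>0$ and finitely many nilmanifolds with the following property. Suppose $b:\mathbb Z\to[-1,1]$ is supported in $[0,N)$ and
$$\sum_{z\in\mathbb Z,\ k\in\mathbb Z^{s+1}}\ \prod_{\omega\in\{0,1\}^{s+1}}b(z+\omega\cdot k)\ge\delta N^{s+2}.$$
Then $|\sum_z b(z)F(a^zg\Gamma)|\ge cN$ for one of these nilmanifolds, some $a,g\in G$, and some $C$-Lipschitz $F:G/\Gamma\to[-1,1]$.

We also use standard facts about lattices [R, Chapter II]. A closed connected subgroup $H\le G$ is *rational* if $H\cap\Gamma$ is a lattice in $H$. A *horizontal character* is a nonzero Lie algebra homomorphism $\eta:\mathfrak g\to\mathbb R$ with $\eta(\log\Gamma)\subset\mathbb Z$. One exists whenever $G$ is nontrivial.

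The centre, the terms of the lower central series, and $\exp(\ker\eta)$ are rational. Dividing by a normal rational subgroup gives a nilmanifold. A discrete subgroup whose logarithms span $\mathfrak g$ is a lattice.

## 2. Theorem 3 implies Theorems 1 and 2

**Proposition 4.** *Let $\pi$ be a compactly supported probability measure on $(\mathbb R^d)^n$, and put*
$$N_r(B)=\iint\prod_i1_B(x+rv_i)\,dx\,d\pi(v).$$
*Suppose that for each $\varepsilon>0$ there is $\theta>0$ such that*
$$|N_r(B)-N_{r'}(B)|\le\varepsilon L^d\tag{1}$$
*whenever $B$ is a Borel subset of a cube of side $L$ and $0<r\le r'\le\min(L,(1+\theta)r)$. Then every $A$ of positive upper Banach density has $N_r(A)>0$ for all large $r$.*

*Proof.* We may assume that $A$ is Borel. Choose cubes $Q_\nu$ of sides $L_\nu\to\infty$ such that $B_\nu=A\cap Q_\nu$ satisfies $L_\nu^{-d}|B_\nu|\to\delta>0$. Let $\mu_\nu$ be the law on $\{0,1\}^{\mathbb Z^n}$ of
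$$\big(1_A(x+z_1v_1+\dots+z_nv_n)\big)_{z\in\mathbb Z^n},$$
where $x$ is uniform in $Q_\nu$ and $v$ is independent of $x$ with law $\pi$.

Along a subsequence, $\mu_\nu$ converges weakly to a measure $\mu$ invariant under the coordinate shifts $T_i$. The event $E$ that the coordinate at $0$ equals $1$ has measure $\delta$. For each integer $j\ge1$, boundary effects vanish in the limit, so
$$p(j):=\mu\Big(\bigcap_iT_i^{-j}E\Big)=\lim_\nu L_\nu^{-d}N_j(B_\nu).$$

By (E), the Cesàro means of $p$ tend to some $c>0$. Take $\varepsilon=c/4$ and the corresponding $\theta$. The mean of $p(j)$ over the integers $j\in[r,(1+\theta)r]$ also tends to $c$ as $r\to\infty$. So for every large real $r$, some such $j$ has $p(j)\ge c/2$. Now (1) gives $\liminf_\nu L_\nu^{-d}N_r(B_\nu)\ge c/4$. ∎

*Proof of Theorem 2.* Place $P=\prod P_j$ in $\bigoplus\mathbb R^{m_j}\subset\mathbb R^d$. We first show that the conclusion of Theorem 3 holds for $P$, by dilating one factor at a time.

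Let $W=\bigoplus_{i\ne j}\mathbb R^{m_i}$ and $V=W^\perp$, so that $\dim V\ge n_j$. Let $Q\subset W$ be the product of the other factors, each dilated by $1$ or by $r$. Replace $R$ by $RS$, average over $S\in SO(V)$, and write $x=R(y+z)$ with $y\in W$ and $z\in V$. For $t\in\{1,r\}$ this gives
$$\Lambda_{tP_j\times Q}\big((f_{a,b})\big)=\int_{SO(d)}\int_W\Lambda_{tP_j}\big((F_a)_{a\in P_j}\big)\,dy\,dR,$$
where the inner form is taken in $V$ and
$$F_a(z)=\prod_{b\in Q}f_{a,b}(R(y+b+z)).$$
The functions $F_a$ lie in $\mathcal B(\dim V,K)$ and vanish for $y$ outside a bounded set. By Theorem 3, changing $t$ from $1$ to $r$ changes the form by $o(1)$, uniformly in the functions. Doing this for $j=1,\dots,l$ proves the claim.

Now let $\pi$ be the law of $(Ra)_{a\in P}$. To check (1), assume $r'\le2r$ and rescale by $1/r$. Split the first copy of $1_{B/r}$ into $O((L/r)^d)$ pieces supported in unit cubes. For each piece, the other functions can be restricted to a ball of radius $K(P,d)$ around that cube. By translation invariance and the claim, each piece contributes $o(r^d)$ to $N_r(B)-N_{r'}(B)$, uniformly as $r'/r\to1$. So (1) holds, and Proposition 4 applies. ∎

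Theorem 1 is the case $l=1$, together with [G]. It remains to prove Theorem 3.

## 3. Uniform functions do not contribute

Write $\Delta_hf(x)=f(x)f(x+h)$ and
$$[f](h_1,\dots,h_s)=\int\Delta_{h_1}\cdots\Delta_{h_s}f\,dx=\int\prod_{\omega\in\{0,1\}^s}f(x+\omega\cdot h)\,dx.$$
For $f\in\mathcal B(d,K)$ this is bounded, and it vanishes if some $|h_j|>2K$. In this section $P$ need not be spherical.

**Lemma 5 (removing vertices).** *Let $d\ge n\ge2$ and $k=n-1$. There is an absolutely continuous probability measure $\tau_P$ on $\mathbb R^k$ such that, for all $f_i\in\mathcal B(d,K)$,*
$$|\Lambda_P(f_1,\dots,f_n)|^{2^k}\le C_{d,K}\iint[f_1](t_1Re_1,\dots,t_kRe_k)\,dR\,d\tau_P(t).$$

*Proof.* We induct on $n$. Since $n\le d$, we may assume that $P\subset e_d^\perp$, that $a_n=0$, and that $a_1=\ell e_1$ with $\ell>0$. Write $a_i=a_i'+c_ie_1$ with $a_i'\perp e_1$. Let $\rho_\theta$ be rotation by $\theta$ in the $(e_1,e_d)$-plane. Then
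$$\rho_{\pm\theta}a_i=a_i^\theta\pm c_i\sin\theta\,e_d,\qquad\text{where } a_i^\theta=a_i'+c_i\cos\theta\,e_1.$$

Replace $R$ by $R\rho_\alpha$ and average over $\alpha$. The factor $f_n(x)$ does not depend on $\alpha$, so Cauchy–Schwarz in $(x,R)$ removes it. Write the two resulting angles as $\varphi\pm\theta$, and absorb $\rho_\varphi$ into $R$. With $\theta$ uniform on the circle, we get
$$|\Lambda_P|^2\le C\,\mathbb E_\theta\iint\prod_{i<n}f_i(x+R\rho_\theta a_i)\,f_i(x+R\rho_{-\theta}a_i)\,dx\,dR.\tag{2}$$
If $n=2$, the right side is $C\,\mathbb E_\theta\int[f_1](2\ell\sin\theta\,Re_d)\,dR$, which has the required form.

Let $n>2$. Replace $R$ by $RS$, average over $S\in SO(d-1)$, and put $x=R(y+ue_d)$ with $y\in\mathbb R^{d-1}$. The right side of (2) becomes
$$C\,\mathbb E_\theta\iint\Lambda_{P_\theta}(g_1,\dots,g_{n-1})\,du\,dR,$$
where $P_\theta=(a_i^\theta)_{i<n}\subset\mathbb R^{d-1}$ and
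$$g_i(y)=\prod_{\pm}f_i\big(R(y+(u\pm c_i\sin\theta)e_d)\big).$$
The points of $P_\theta$ are distinct when $\cos\theta\ne0$. The $g_i$ lie in $\mathcal B(d-1,K)$ and vanish when $|u|>K$.

Raise to the power $2^{k-1}$, and apply Hölder's inequality and the induction hypothesis. Then use the identity
$$\int[g_1](h_1,\dots,h_{k-1})\,du=[f_1](Rh_1,\dots,Rh_{k-1},2\ell\sin\theta\,Re_d).$$
Since $k<d$, the frame $(RSe_1,\dots,RSe_{k-1},Re_d)$ has the same law as $(Re_1,\dots,Re_k)$.

We obtain the lemma with $\tau_P$ equal to the law of $(t',2\ell\sin\theta)$, where $t'$ has law $\tau_{P_\theta}$ given $\theta$. This recursion depends measurably on the configuration, and $\tau_P$ is absolutely continuous by Fubini's theorem. ∎

The boxes in Lemma 5 have orthogonal edges, so they form a null set among all parallelepipeds. We deal with this by a direct argument in the spirit of the concatenation theorems of Tao and Ziegler.

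A *bounded sequence* is a sequence $(f_\nu)$ in a fixed $\mathcal B(d,K)$. For a nonzero subspace $V\subset\mathbb R^d$, call a bounded sequence *$V$-uniform* if
$$\int_{V^s}|[f_\nu](h)|\,dh\to0\quad\text{for every }s\ge1.$$
*Uniform* means $\mathbb R^d$-uniform. The next lemma is the usual generalized von Neumann inequality.

**Lemma 6.** *Let $(f_\nu)$ be $V$-uniform, let $T_1,\dots,T_l\in GL(V)$, and let $|g_{j,\nu}|\le1$ be real Borel functions. Then*
$$I_\nu(v)=\int f_\nu(x)\prod_jg_{j,\nu}(x+T_jv)\,dx$$
*tends to $0$ in $L^1_{\rm loc}(V)$.*

*Proof.* On any Euclidean space, let $|F|\le1$ be supported in a fixed ball. For $0\le j\le l$, let $|G_j|\le1$ be invariant under translation by a subspace $W_j$. Cauchy–Schwarz over $W_0^\perp$ gives
$$\Big|\int F\prod_{j\ge0}G_j\Big|^2\le C\int_{W_0}\int\Delta_wF\prod_{j\ge1}\Delta_wG_j\ dw.$$
By Hölder's inequality and induction,
$$\Big|\int F\prod_{j\ge0}G_j\Big|^{2^{l+1}}\le C\int_{W_0\times\dots\times W_l}[F](w)\,dw.$$

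Apply this on $\mathbb R^d\times V$ with $F(x,v)=f_\nu(x)1_B(v)$, where $B\subset V$ is a ball. Take $G_0=\operatorname{sgn}I_\nu(v)$ and $W_0=V\times\{0\}$. For $j\ge1$ take $G_j=g_{j,\nu}(x+T_jv)$ and $W_j=\{(T_jh,-h):h\in V\}$. Then
$$\Big(\int_B|I_\nu|\Big)^{2^{l+1}}\le C\int_{V^{l+1}}|[f_\nu](h_0,T_1h_1,\dots,T_lh_l)|\,dh\to0.\qquad∎$$

**Lemma 7.** *Let $(f_\nu)$ be $V$-uniform, let $s\ge1$, and let $e$ range over the unit sphere of $V$.*

*(a) The sequence is $V'$-uniform for every subspace $V'\supset V$.*

*(b) $\displaystyle\int\!\!\int_{\mathbb R^s}|[f_\nu](u_1e,\dots,u_se)|\,du\,de\to0$.*

*(c) If $\dim V=2$ and $J$ is a right-angle rotation of $V$, then*
$$\int\!\!\int_{\mathbb R^{s+1}}|[f_\nu](te,u_1Je,\dots,u_sJe)|\,dt\,du\,de\to0.$$

*Proof.* (a) For fixed $h\in(V')^s$, apply Lemma 6 to $v\mapsto[f_\nu](h_1+v,\dots,h_s+v)$. The maps are $T_\omega=(\sum_j\omega_j)\mathrm{Id}$ for $\omega\ne0$. Integrate over $v$ in the unit ball of $V$ and over $h$, using dominated convergence. The integral over $h$ does not depend on $v$, so (a) follows.

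(b) Apply Lemma 6 to $v\mapsto[f_\nu](u_1v,\dots,u_sv)$. The maps $(\omega\cdot u)\mathrm{Id}$, $\omega\ne0$, are invertible for almost every $u$. Integrate over $1\le|v|\le2$ and over $u$, again using dominated convergence. Then pass to polar coordinates in $v$ and rescale $u$.

(c) Argue as in (b). The maps are now $\omega_0t\,\mathrm{Id}+(\omega\cdot u)J$ with $(\omega_0,\omega)\ne0$. They are invertible for almost every $(t,u)$. ∎

**Proposition 8.** *Let $d\ge n\ge2$ and $r_\nu\to1$. If $(f_{1,\nu}),\dots,(f_{n,\nu})$ are bounded sequences and one of them is uniform, then $\Lambda_{r_\nu P}(f_{1,\nu},\dots,f_{n,\nu})\to0$.*

*Proof.* Dilating the functions preserves uniformity, so we may assume $r_\nu=1$. After relabelling, $f_\nu=f_{1,\nu}$ is uniform. We claim that for $1\le k\le n-1$ and all $s\ge1$,
$$\iiint\big|[f_\nu](t_1Re_1,\dots,t_{k-1}Re_{k-1},u_1Re_k,\dots,u_sRe_k)\big|\,du\,dt\,dR\to0.\tag{3}$$
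For $k=1$ this is Lemma 7(b).

Assume (3) for $k$. By diagonalization, every subsequence has a further subsequence along which
$$g_\nu=\Delta_{t_1Re_1}\cdots\Delta_{t_{k-1}Re_{k-1}}f_\nu$$
is $\mathbb RRe_k$-uniform for almost every $(R,t)$. By Lemma 7(a), $(g_\nu)$ is then $V$-uniform for $V=\operatorname{span}(Re_k,Re_{k+1})$.

Apply Lemma 7(c) to $(g_\nu)$, and integrate over $(R,t)$ by dominated convergence. Multiplying $R$ on the right by a rotation of the $(e_k,e_{k+1})$-plane preserves both $dR$ and $g_\nu$. So the average over $e$ can be absorbed into $R$. This gives (3) for $k+1$ along the further subsequence, and hence along the whole sequence.

Take $k=n-1$ and $s=1$. The functions $t\mapsto\int|[f_\nu](t_1Re_1,\dots,t_kRe_k)|\,dR$ are uniformly bounded and tend to $0$ in $L^1(\mathbb R^k)$. They therefore tend to $0$ in $L^1(\tau_P)$, and Lemma 5 finishes the proof. ∎

## 4. An inverse theorem on $\mathbb R^d$

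A *nil-family* is a sequence of functions
$$\phi_\nu(x)=F(\exp(X_\nu(x))\Gamma),\qquad x\in\mathbb R^d.$$
Here the nilmanifold $G/\Gamma$ and the continuous function $F:G/\Gamma\to[-1,1]$ are fixed. The $X_\nu:\mathbb R^d\to\mathfrak g$ are polynomials of bounded degree, with no restriction on their coefficients.

**Proposition 9.** *If a bounded sequence $(f_\nu)$ is not uniform, then along a subsequence there is a nil-family with $\inf_\nu|\int f_\nu\phi_\nu|>0$.*

*Proof.* **Discretization.** After a fixed translation and dilation, the $f_\nu$ are supported in $[0,1)^d$. We have
$$\int[f](h_1,\dots,h_s)^2\,dh=\int[f](h_1,\dots,h_{s+1})\,dh.$$
So for some $s\ge1$, and along a subsequence, the right side is bounded below for $f=f_\nu$.

Changing $f_\nu$ by $o(1)$ in $L^1$, we may assume that $f_\nu(x)=b_\nu(\lfloor Mx\rfloor)$. Here $M=M_\nu$ is an integer, and $b_\nu:\mathbb Z^d\to[-1,1]$ is supported in $\{0,\dots,M-1\}^d$.

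Fix the fractional parts of $Mx$ and of each $Mh_j$. The remaining sum is a Gowers inner product of translates of $b_\nu$. The Gowers–Cauchy–Schwarz inequality therefore gives
$$\sum_{z,k_1,\dots,k_{s+1}\in\mathbb Z^d}\ \prod_\omega b_\nu(z+\omega\cdot k)\ge cM^{d(s+2)}.$$

The linear map $\lambda(z)=\sum_jz_j(2M)^{j-1}$ sends $\{0,\dots,M-1\}^d$ into $[0,(2M)^d)$. On this box, $z+z'=w+w'$ holds if and only if $\lambda(z)+\lambda(z')=\lambda(w)+\lambda(w')$. So $\lambda$ matches the parallelepipeds in the box with those in its image, and (I) applies.

By the pigeonhole principle and the Arzelà–Ascoli theorem, we can fix $G/\Gamma$ and $F$ along a subsequence. We obtain
$$\Big|\sum_zb_\nu(z)F(p_\nu(z)\Gamma)\Big|\ge c'M^d,\qquad p_\nu(z)=a_\nu^{\lambda(z)}g_\nu.\tag{4}$$

**Suspension.** We return to a real variable by a variant of the standard lifting of polynomial orbits to linear ones (cf. [GTZ]). Let $G_0=G_1=G$ and $G_{j+1}=[G,G_j]$. Let $\mathfrak p$ consist of the polynomials $\sum_\alpha z^\alpha X_\alpha$ on $\mathbb R^d$ with $X_\alpha\in\mathfrak g_{|\alpha|}$. This is a finite-dimensional, translation-invariant, nilpotent Lie algebra. The group $\mathcal P=\exp\mathfrak p$, with pointwise multiplication, contains every $p_\nu$.

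The subgroup $\mathcal P_{\mathbb Z}=\{p\in\mathcal P:p(\mathbb Z^d)\subset\Gamma\}$ is discrete, because $p$ is determined by its values on a fixed finite subset of $\mathbb Z^d$. It contains the maps $z\mapsto\gamma^{z^\alpha}$ with $\gamma\in\Gamma\cap G_{|\alpha|}$, whose logarithms span $\mathfrak p$. So it is a lattice.

Let $\tilde G=\mathbb R^d\ltimes\mathcal P$. Write its elements as $T_yp$, where $T_ypT_{-y}=p(\cdot+y)$. To see that $\tilde G$ is nilpotent, filter $\mathfrak p$ by the ideals of $\mathfrak g_j$-valued polynomials. On the successive quotients, $\mathfrak p$ acts trivially and the Lie algebra $\mathbb R^d$ lowers degrees. The subgroup $\tilde\Gamma=\mathbb Z^d\ltimes\mathcal P_{\mathbb Z}$ is a lattice in $\tilde G$.

Fix a nonzero continuous function $0\le\psi\le1$ with compact support in $(0,1)^d$. Define
$$\tilde F(T_yp\tilde\Gamma)=\sum_{z\in\mathbb Z^d}\psi(y-z)F(p(z)\Gamma).$$
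The sum is unchanged by right multiplication by $\mathcal P_{\mathbb Z}$. It is also unchanged by right multiplication by $T_{-k}$, $k\in\mathbb Z^d$, since $T_ypT_{-k}=T_{y-k}\,p(\cdot+k)$. So $\tilde F$ is well defined and continuous.

By the Baker–Campbell–Hausdorff formula, $\phi_\nu(x)=\tilde F(T_{Mx}p_\nu\tilde\Gamma)$ is a nil-family. Finally,
$$\int f_\nu\phi_\nu=M^{-d}\Big(\int\psi\Big)\sum_zb_\nu(z)F(p_\nu(z)\Gamma),$$
and (4) completes the proof. ∎

## 5. Equidistribution of analytic families

Let $Y=\mathbb R^d\times SO(d)$, with Haar measure $dy$. Let $\mathcal E$ be a finite-dimensional space of real-analytic functions on $Y$ that contains the constants.

The next lemma is a version of the Green–Leibman criterion (see [GT]) for analytic families. Related results on dilated curves are due to Björklund–Fish and Kra–Shah–Sun.

**Lemma 10.** *Let $H/\Sigma$ be a nilmanifold with Haar probability measure $dw$. Let $h_\nu=\exp X_\nu$ with $X_\nu\in\mathcal E\otimes\mathfrak h$. Suppose that $\eta\circ X_\nu\to\infty$ in $\mathcal E/\mathbb R$ for every horizontal character $\eta$. Then for all $\Phi\in C_c(Y\times H/\Sigma)$,*
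$$\int\Phi(y,h_\nu(y)\Sigma)\,dy\to\iint\Phi(y,w)\,dw\,dy.$$

*Proof.* We induct on $\dim H$, the case of the trivial group being clear. Pass to a subsequence along which the left side converges to $\int\Phi\,d\mu$ for all $\Phi$. We must show that $\mu=dy\,dw$.

**Reduction to a one-dimensional centre.** Let $Z$ be the centre of $H$. If $Z'\subset Z$ is a nontrivial rational subgroup, the hypothesis passes to $H/Z'$. By induction, $\mu$ agrees with $dy\,dw$ on $Z'$-invariant test functions.

By Fourier expansion on the torus $Z/(Z\cap\Sigma)$, it suffices to treat those $\Phi$ with $\Phi(y,zw)=\chi(z)\Phi(y,w)$ for a character $\chi$. If $\chi=1$ or $\dim Z\ge2$, such a $\Phi$ is invariant under some $Z'$, and we are done. So assume that $\dim Z=1$ and $\chi\ne1$.

For any test function put $\Pi\Phi(y,w)=\int\overline{\chi(z)}\,\Phi(y,zw)\,dz$, integrating over the torus. Since $|\Pi\Phi|$ is $Z$-invariant,
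$$\Big|\int\Pi\Phi\,d\mu\Big|\le\iint|\Pi\Phi|\,dw\,dy\le\iint|\Phi|\,dw\,dy.$$
Hence $\int\Pi\Phi\,d\mu=\iint\Phi\kappa\,dw\,dy$ for a bounded function $\kappa$ satisfying $\kappa(y,zw)=\overline{\chi(z)}\kappa(y,w)$. It remains to show that $\kappa=0$.

**Invariance under a one-parameter group.** Let $D$ belong to a fixed basis of left-invariant vector fields on $Y$. The $\mathfrak h$-valued functions
$$W_\nu=(Dh_\nu)h_\nu^{-1}=\sum_{k\ge0}\frac{(\operatorname{ad}X_\nu)^k\,DX_\nu}{(k+1)!}$$
lie in a fixed finite-dimensional space of analytic functions, since the sum is finite. For a horizontal character $\eta$ we have $\eta\circ W_\nu=D(\eta\circ X_\nu)$. As $Y$ is connected, the hypothesis lets us choose $D$ and a subsequence with
$$\|W_\nu\|\to\infty,\qquad W_\nu/\|W_\nu\|\to W\ne0.$$
By analyticity, $W(y)\ne0$ for almost every $y$.

For $U\in\mathfrak h$, let $\partial_U$ denote differentiation along $w\mapsto\exp(tU)w$. For smooth, compactly supported $\Phi$,
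$$0=\int D\big[\Phi(y,h_\nu(y)\Sigma)\big]\,dy=\int\big(D\Phi+\partial_{W_\nu(y)}\Phi\big)(y,h_\nu(y)\Sigma)\,dy.$$
Dividing by $\|W_\nu\|$ and passing to the limit gives $\int\partial_{W(y)}\Phi\,d\mu=0$. Since $\Pi$ commutes with every $\partial_U$, it follows that $\iint\kappa\,\partial_{W(y)}\Phi\,dw\,dy=0$.

Take $\Phi=\alpha(y)\beta(w)$, with $\beta$ in a countable $C^1$-dense set of smooth functions. We find that, for almost every $y$, the function $\kappa(y,\cdot)$ is invariant under $\exp(\mathbb RW(y))$.

**Mautner's argument.** Suppose that $\xi\in L^2(H/\Sigma)$ is invariant under $\exp(\mathbb RU)$, where $U$ is not central. Choose $U'$ with $[U,U']\ne0$. Let $j\ge1$ be maximal with $U''=(\operatorname{ad}U)^jU'\ne0$. As $s\to\infty$,
$$\exp(sU)\exp(ts^{-j}U')\exp(-sU)\to\exp(tU''/j!).$$
The element on the left moves $\xi$ by the same $L^2$ distance as $\exp(ts^{-j}U')$ does, and this distance tends to $0$. So $\xi$ is invariant under $\exp(\mathbb RU'')$.

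The vector $U''$ lies deeper than $U$ in the lower central series. Repeating the step, we reach a nonzero central vector. Since $\dim Z=1$, we conclude that $\kappa(y,\cdot)$ is $Z$-invariant for almost every $y$. As $\chi\ne1$, this forces $\kappa=0$. ∎

## 6. Stability for nil-families

From now on $P$ is spherical. After translating and rescaling, we assume that $|a_i|=1$ for all $i$.

**Lemma 11.** *Let $d\ge2$, let $q_1,\dots,q_n$ be polynomials on $\mathbb R^d$, and put*
$$S(x,R,r)=\sum_iq_i(x+rRa_i).$$
*If $S(x,R,1)$ is constant on $Y$, then $S$ is constant.*

*Proof.* Subtracting a constant from $q_1$, we may assume that $S(x,R,1)=0$. Let $L_{jk}$ differentiate in $R$ along left multiplication by rotations of the $(e_j,e_k)$-plane. Put $\mathcal C=\sum_{j<k}L_{jk}^2$.

On functions of the unit vector $Ra_i$, the operator $\mathcal C$ acts as the spherical Laplacian. The polar form of the Euclidean Laplacian $\nabla^2$ therefore gives
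$$r^2\nabla_x^2S=(r\partial_r)^2S+(d-2)\,r\partial_rS+\mathcal CS.\tag{5}$$
Every summand of $S$ satisfies this same equation because every $|a_i|$ equals $1$.

Suppose that $S\ne0$, and view $S$ as a polynomial in $x$. Take a monomial of maximal degree, with nonzero coefficient $\sum_{l\ge0}r^ls_l(R)$. This monomial does not occur on the left of (5). Hence
$$\mathcal Cs_l=-l(l+d-2)s_l\quad\text{for every }l.$$
These eigenvalues are distinct, so the nonzero $s_l$ are linearly independent. But setting $r=1$ gives $\sum_ls_l=0$, a contradiction. ∎

For non-spherical $P$, one can choose $q_i=c_i|x|^2$ so that $S=r^2$. This is the source of Graham's counterexamples.

**Proposition 12.** *Let $(\phi_{i,\nu})$ be nil-families, let $\zeta_i\in C_c(\mathbb R^d)$, and let $r_\nu\to1$. Then*
$$(\Lambda_{r_\nu P}-\Lambda_P)(\zeta_1\phi_{1,\nu},\dots,\zeta_n\phi_{n,\nu})\to0.$$

*Proof.* It suffices to show that every subsequence has a further subsequence along which this holds. Let $G/\Gamma$ be the product of the $n$ nilmanifolds, and let $F$ be the tensor product of the $n$ functions. With $y=(x,R)$,
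$$\prod_i\phi_{i,\nu}(x+rRa_i)=F(g_\nu(y,r)\Gamma),\qquad\log g_\nu(y,r)=\big(X_{i,\nu}(x+rRa_i)\big)_{i\le n}.$$

Let $m$ bound the degrees of the $X_{i,\nu}$. Let $\mathcal L$ be the Lie algebra generated, under the pointwise bracket, by all maps
$$(x,R,r)\mapsto\big(X_i(x+rRa_i)\big)_{i\le n},\tag{6}$$
where $X_i$ is a polynomial of degree at most $m$ with values in the $i$th Lie algebra. Brackets preserve the form (6), and nilpotency bounds the degrees that arise. So $\mathcal L$ is finite-dimensional and nilpotent, and it contains the constants.

Let $\mathcal S$ be the span of $1$ and the scalar coordinates of the elements of $\mathcal L$. This is a finite-dimensional space of functions of the type considered in Lemma 11. For a rational subgroup $H\le G$, let $\mathcal L_H$ consist of the $\mathfrak h$-valued elements of $\mathcal L$.

**Factorization.** We adapt the factorization of Green and Tao [GT], keeping every factor inside the group $\exp\mathcal L$. Choose a rational subgroup $H$ of least dimension for which, along some subsequence,
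$$g_\nu=\epsilon_\nu h_\nu\gamma_\nu,\qquad(\epsilon_\nu)\text{ bounded in }\exp\mathcal L,\quad h_\nu\in\exp\mathcal L_H,\quad\gamma_\nu\in\Gamma.$$
Such a factorization exists for $H=G$. We claim that for every horizontal character $\eta$ of $H/(H\cap\Gamma)$,
$$\eta\circ\log h_\nu\to\infty\quad\text{in }\mathcal S/\mathbb R.\tag{7}$$

If not, pass to a subsequence on which it is bounded in $\mathcal S/\mathbb R$. The homomorphism $\eta\circ\log:H\to\mathbb R$ maps $H\cap\Gamma$ onto a nonzero subgroup of $\mathbb Z$. So there are $\gamma_\nu'\in H\cap\Gamma$ such that $\eta\circ\log(h_\nu\gamma_\nu')$ is bounded in $\mathcal S$.

The linear map $X\mapsto\eta\circ X$ on $\mathcal L_H$ has a linear right inverse on its image. Hence there is a bounded sequence $X_\nu'\in\mathcal L_H$ with $\eta\circ X_\nu'=\eta\circ\log(h_\nu\gamma_\nu')$. Now
$$g_\nu=\big(\epsilon_\nu\exp X_\nu'\big)\,\big(\exp(-X_\nu')h_\nu\gamma_\nu'\big)\,\big((\gamma_\nu')^{-1}\gamma_\nu\big).$$
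The middle factor takes values in the smaller rational subgroup $\exp(\ker\eta)$. This contradicts the choice of $H$ and proves (7).

**Restriction to one radius.** Let $\mathcal E$ be the span of the functions $S(\cdot,r)$ with $S\in\mathcal S$ and $r\in\mathbb R$. Each $S$ is polynomial in $r$, so $\mathcal E$ is a finite-dimensional space of analytic functions on $Y$.

The linear maps $\mathcal S/\mathbb R\to\mathcal E/\mathbb R$ given by $S\mapsto S(\cdot,r)$ depend continuously on $r$. By Lemma 11, the map at $r=1$ is injective. So these maps are uniformly bounded below for $r$ near $1$. By (7), Lemma 10 applies to $h_\nu(\cdot,\rho_\nu)$ for *every* sequence $\rho_\nu\to1$.

Pass to a subsequence with $\epsilon_\nu\to\epsilon$. Uniform continuity on compact sets and Lemma 10 give
$$\Lambda_{\rho_\nu P}(\zeta_1\phi_{1,\nu},\dots,\zeta_n\phi_{n,\nu})\to\int_Y\int_{H/(H\cap\Gamma)}F(\epsilon(y,1)w)\prod_i\zeta_i(x+Ra_i)\,dw\,dy.$$
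The limit is the same for $\rho_\nu=r_\nu$ and for $\rho_\nu=1$. ∎

## 7. Proof of Theorem 3

Suppose the theorem fails. Then there are $r_\nu\to1$ and bounded sequences $(f_{i,\nu})$ such that $D_\nu=\Lambda_{r_\nu P}-\Lambda_P$ satisfies
$$\inf_\nu|D_\nu(f_{1,\nu},\dots,f_{n,\nu})|>0.\tag{8}$$
We replace the functions by nil-families one at a time, using dual functions as in work of Peluse and of Manners.

We have $D_\nu(f,f_{2,\nu},\dots,f_{n,\nu})=2\int fu_\nu$, where
$$u_\nu(x)=\frac12\int\Big(\prod_{i>1}f_{i,\nu}(x+r_\nu R(a_i-a_1))-\prod_{i>1}f_{i,\nu}(x+R(a_i-a_1))\Big)dR.$$
The $u_\nu$ form a bounded sequence. By (8) and Cauchy–Schwarz, $\|u_\nu\|_2$ is bounded below. Hence so is
$$D_\nu(u_\nu,f_{2,\nu},\dots,f_{n,\nu})=2\|u_\nu\|_2^2.$$

By Proposition 8, $(u_\nu)$ is not uniform. By Proposition 9, along a subsequence there is a nil-family $(\phi_{1,\nu})$ with $\inf_\nu|\int u_\nu\phi_{1,\nu}|>0$. Choose $\zeta_1\in C_c(\mathbb R^d)$ with $0\le\zeta_1\le1$ and $\zeta_1=1$ on the supports of all the $u_\nu$. Then (8) still holds with $f_{1,\nu}$ replaced by $\zeta_1\phi_{1,\nu}$.

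Repeat this for $i=2,\dots,n$. The result contradicts Proposition 12. This proves Theorem 3, and with it Theorems 1 and 2. ∎

## 8. Remarks

**Progressions with $\ell^p$ gaps.** Proposition 4 also answers Problem 4 of Durcik and Kovač [DK], which is listed as open for $n\ge4$ in [KS].

*Let $n\ge3$, $p\in[1,\infty)\setminus\{1,\dots,n-1\}$ and $d\ge2^{n+3}(n+p)$. For all large $r$, a set of positive upper Banach density in $\mathbb R^d$ contains a progression $x,x+y,\dots,x+(n-1)y$ with $\|y\|_p=r$.*

To see this, let $\pi$ be the law of $(0,y,\dots,(n-1)y)$. Here $y$ is distributed according to the measure $\sigma$ on the $\ell^p$ unit sphere used in [DK], normalized to have mass $1$. By [DK, Proposition 7], replacing $\sigma$ by its mollification $\sigma*\varphi_\varepsilon$ changes $N_r(B)$ by $O(\varepsilon^{1/3})$, uniformly for $B\subset[0,1]^d$ and $r\le1$. Dilation is continuous on $L^1$, so the mollified count satisfies (1) for each fixed $\varepsilon$. Hence $N_r$ satisfies (1) for $L=1$, and by scaling for all $L$.

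**What is not proved.** The argument gives no rate in Theorem 3, and the dimension $d\ge n$ is not claimed to be optimal. In particular, it does not decide whether non-degenerate triangles are $2$-unavoidable. It also says nothing about copies of one prescribed size.
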